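\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Rotating shrinkers and convex breathers]{Rotating shrinkers and convex breathers\\ of the anisotropic mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

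\begin{document}

\begin{abstract}
We show that a convex hypersurface moving by anisotropic mean curvature need not approach a homothetically shrinking solution. For every $n\ge2$ there is a real analytic, uniformly elliptic anisotropy on $\R^{n+1}$ whose flow has a closed, uniformly convex solution that contracts to a point while its shape changes periodically in logarithmic time. The singularity is of type I, its tangent flows form a circle, and none of them is homothetic. Consequently Huisken's monotonicity formula has no analogue for general anisotropies, even among convex bodies. The anisotropy is even for $n\ge3$. For $n\ge4$ the solution is a soliton, which rotates rigidly as it shrinks. The range $n\ge2$ is optimal. The proof reduces the flow to a planar ordinary differential equation, whose angular speed is computed by a flux identity.
\end{abstract}

\maketitle

\section{Introduction}

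The anisotropic mean curvature flow is the gradient flow of a surface energy $\int_\Sigma\Phi(\nu)$ in the geometry defined by $\Phi$ \cite{BP}. It moves a hypersurface with normal velocity $-\Phi(\nu)H_\Phi$, where $H_\Phi$ is the first variation of the energy. The Wulff shape of $\Phi$ shrinks homothetically, as the round sphere does in the isotropic case. In that case Huisken proved that every closed convex hypersurface becomes round as it disappears \cite{Hu84}, and his monotonicity formula shows that every type I singularity is modelled on a homothetic solution \cite{Hu90}.

For plane curves this picture survives the anisotropy. Gage \cite{Ga} proved that convex curves converge, after rescaling, to the Wulff shape when $\Phi$ is even. Gage and Li \cite{GL} obtained subsequential convergence to a homothetic solution for general $\Phi$; see also Andrews \cite{An98}. In higher dimensions convexity is preserved \cite{CC}, and convergence to the Wulff shape is known for the volume-preserving flow \cite{An01} and for the inverse flow \cite{Xi}. For the contracting flow, Paolini and Pasquarelli \cite{PP} found that crystalline Wulff shapes in $\R^3$ can be unstable; see also Novaga and Paolini \cite{NP}. These are the closest earlier results. They indicate that the limit shape need not be the Wulff shape, and they leave the following question.

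\begin{quote}
\emph{Are the singularities of the anisotropic mean curvature flow modelled on homothetic solutions, at least for convex hypersurfaces with type I curvature growth?}
\end{quote}

The difficulty is that no monotonicity formula is known for general $\Phi$, even in the stationary case \cite{Al,DR}. To our knowledge, the question has been open for hypersurfaces of every dimension $n\ge2$. In this paper we answer it negatively in all these dimensions (Theorems~\ref{thm:breather} and~\ref{thm:rot}).

Our rotating solitons are motivated by the work of dos Reis, Adriano and Furtado \cite{RAF} on the inverse mean curvature flow. They look for solutions that move along a Killing field commuting with a symmetry group, reduce the problem to an ordinary differential equation, and control it through the flux of the Killing field. For $n\ge4$, our solutions of the rescaled anisotropic flow also move along a Killing field. Our reduction uses a centre manifold where theirs uses cohomogeneity one. The flux, which for them excludes closed solitons, has a loose analogue here that gives the angular speed of a closed one (Lemma~\ref{lem:flux}). That symmetry-breaking solutions tend to drift in the absence of reflections is a familiar principle of equivariant dynamics \cite{Kr}. It fails for gradient systems, and our equation is a gradient system up to second order at the Wulff shape. The main work is to prove that the third-order flux does not vanish.

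The symmetry of the examples depends on the dimension:
\begin{itemize}[nosep]
\item in $\R^3$ the anisotropy has fivefold rotational symmetry;
\item in $\R^4$ it has tenfold symmetry and is even;
\item in $\R^{n+1}$, $n\ge4$, it is even and invariant under a circle of rotations, and the solution turns rigidly along this circle.
\end{itemize}

Section~\ref{sec:main} states the results, and Section~\ref{sec:prelim} collects the identities we need. Section~\ref{sec:red} carries out the reduction. In Section~\ref{sec:model} we construct anisotropies to which it applies, and in Section~\ref{sec:torque} we perturb them to make the flux nonzero.

\section{Main results}\label{sec:main}

\subsection{Setting}
Let $n\ge2$. For a function $h$ on $\Sp^n$ we write $Q[h]=\nabla^2h+h\,\Id$. An \emph{anisotropy} is a smooth function $\Phi>0$ on $\Sp^n$ with $Q[\Phi]>0$, extended to $\R^{n+1}$ by homogeneity of degree one. It is the support function of its Wulff shape $W$. On the boundary of a uniformly convex body with support function $h$,
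\[
H_\Phi=\operatorname{div}_\Sigma D\Phi(\nu)=\tr\big(Q[h]^{-1}Q[\Phi]\big),
\]
and the flow reads
\begin{equation}\label{eq:flow}
\partial_th=-\Phi\,\tr\big(Q[h]^{-1}Q[\Phi]\big).
\end{equation}

\begin{definition}
Let $(K_t)_{t<0}$ be a family of smooth, uniformly convex bodies that solves \eqref{eq:flow}. It is \emph{homothetic} if $K_t=\sqrt{-t}\,K_{-1}$. It is a \emph{breather} if it is not homothetic and $K_{\varrho^2t}=\varrho K_t$ for some $\varrho\in(0,1)$ and all $t<0$.
\end{definition}

We set
\[
B[u]=Q[\Phi]^{-1}Q[\Phi u],\qquad g=\Phi^{-1}Q[\Phi],\qquad d\mu=\Phi\det Q[\Phi]\,d\nu .
\]
We regard $g$ as a Riemannian metric on $\Sp^n$; then $B[u]$ is $g$-symmetric. The substitution
\begin{equation}\label{eq:subst}
h=\sqrt{-2nt}\;\Phi\,(1+u),\qquad \tau=-\frac{\log(-t)}{2n},
\end{equation}
turns \eqref{eq:flow} into
\begin{equation}\label{eq:resc}
\partial_\tau u=n(1+u)-\tr\big(\Id+B[u]\big)^{-1}.
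\end{equation}
Small nonconstant periodic solutions of \eqref{eq:resc} give breathers. The Wulff shape is $u=0$, and the linearisation there is
\[
Lu=\tr B[u]+nu .
\]

\subsection{Results in dimension $n$}

\begin{theorem}[Convex breathers]\label{thm:breather}
For every $n\ge2$ there is a real analytic anisotropy $\Phi$ on $\R^{n+1}$ for which \eqref{eq:flow} has a breather. If $n\ge3$, then $\Phi$ is even and the bodies $K_t$ are centrally symmetric.
\end{theorem}

\begin{theorem}[Rotating shrinkers]\label{thm:rot}
If $n\ge4$, the breather of Theorem~\ref{thm:breather} can be taken of the form
\[
K_t=\sqrt{-t}\;e^{\omega\log(-t)X}K_{-1},
\]
where $\omega\neq0$ and $X\in\mathfrak{so}(n+1)$ generates a circle of rotations that preserves $\Phi$ but not $K_{-1}$. Thus the position vector $F$ of $\partial K_{-1}$ satisfies the soliton equation
\[
\Phi(\nu)H_\Phi=\big\la\tfrac12F+\omega XF,\nu\big\ra .
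\]
\end{theorem}

\begin{corollary}\label{cor:main}
The solutions of Theorem~\ref{thm:breather} have the following properties.
\begin{enumerate}[label=(\roman*)]
\item They contract to the origin at $t=0$, with principal curvatures comparable to $(-t)^{-1/2}$. The tangent flows at this singularity form a circle, and none of them is homothetic.
\item No sequence $(-t_j)^{-1/2}K_{t_j}$ converges to a body that shrinks homothetically.
\item If $\mathcal E$ is any real function on convex bodies such that $\mathcal E((-t)^{-1/2}K_t)$ is monotone in $t$, then this quantity is constant. Hence the rescaled flow has no monotone quantity that is constant only on homothetic solutions.
\end{enumerate}
\end{corollary}

\begin{remark}
By \cite{GL} there are no such solutions for $n=1$. We do not know whether the anisotropy can be taken even when $n=2$. We treat only the mobility $\Phi(\nu)$ in \eqref{eq:flow}.
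\end{remark}

\subsection{Resonant anisotropies}
Write the points of $\R^{n+1}$ as $(x,y)\in\R^2\times\R^m$, with $m=n-1$. We use the following group $G\subset O(n+1)$.
\begin{itemize}[nosep]
\item If $n=2$, $G$ is generated by the rotation of $x$ through $2\pi/5$.
\item If $n=3$, $G$ is generated by the rotation of $x$ through $\pi/5$ and by $y\mapsto-y$.
\item If $n\ge4$, $G$ is generated by $-\Id$ and by the maps $e^{tX}$ that rotate both $x$ and $(y_1,y_2)$ through the angle $t$.
\end{itemize}
Each $R\in G$ rotates $x$ through an angle $\theta$, and we put $\chi(R)=e^{2i\theta}$. The image of $\chi$ is the group of fifth roots of unity if $n\le3$, and the unit circle if $n\ge4$. A complex function $Y$ is \emph{of class $\chi$} if $Y\circ R=\chi(R)Y$ for all $R\in G$. If $Y\ne0$, its real and imaginary parts are then linearly independent.

Let $\sigma_k(u_1,\dots,u_k)$ be the polarisation of the $k$-th elementary symmetric function of the eigenvalues of $B[u]$, extended complex multilinearly. Thus
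\begin{equation}\label{eq:sigma}
\sigma_1(u)=\tr B[u],\qquad 2\sigma_2(u,v)=\sigma_1(u)\sigma_1(v)-\tr\big(B[u]B[v]\big),
\end{equation}
and $\sigma_3=0$ when $n=2$.

\begin{definition}
A $G$-invariant anisotropy is \emph{resonant} if $\ker L$ is spanned by the real and imaginary parts of a function $Y$ of class $\chi$ with $\int|Y|^2d\mu=1$. We then define its \emph{torque} $\T$ and a $G$-invariant function $Z$ by
\begin{align*}
\T&=\im\int\bar Y^2\sigma_2(Y,Y)\,d\mu,\\
Z&=\tr\big(B[Y]B[\bar Y]\big)-2n|dY|_g^2+n(2n+1)|Y|^2 .
\end{align*}
\end{definition}

The results above follow from the next two theorems.

\begin{theorem}\label{thm:red}
Let $\Phi$ be resonant, with $Z\not\equiv0$ and $\T\ne0$. Then there are numbers $p$ arbitrarily close to $0$ for which the flow of $\Phi(1+pZ)$ has a breather. It is centrally symmetric if $n\ge3$, and of the form given in Theorem~\ref{thm:rot} if $n\ge4$.
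\end{theorem}

\begin{theorem}\label{thm:exist}
For every $n\ge2$ there is a real analytic resonant anisotropy with $Z\not\equiv0$ and $\T\ne0$.
\end{theorem}

\section{Preliminaries and general properties}\label{sec:prelim}

Let $\mathcal D$ be the mixed discriminant, normalised by $\mathcal D(A,\dots,A)=\det A$. The form
\[
M(u_0,\dots,u_n)=\int u_0\,\mathcal D\big(B[u_1],\dots,B[u_n]\big)\,d\mu
\]
is $n+1$ times the mixed volume of $\Phi u_0,\dots,\Phi u_n$. It is therefore symmetric in all its arguments \cite[Chapter~5]{Sc}. Since $B[1]=\Id$,
\begin{equation}\label{eq:sym}
\int u_0\,\sigma_k(u_1,\dots,u_k)\,d\mu\quad\text{is symmetric in }u_0,\dots,u_k .
\end{equation}
Expanding $Q[\Phi u]$ gives
\begin{equation}\label{eq:B}
g(B[u]V,V)=\nabla^2u(V,V)+2\,d\log\Phi(V)\,du(V)+u\,g(V,V).
\end{equation}
So $\Delta=\sigma_1-n$ is $\mu$-symmetric, annihilates constants and has principal part $g^{ij}\partial_i\partial_j$. It is the weighted Laplacian of $(g,\mu)$, known as the Hilbert--Brunn--Minkowski operator \cite{KM,Mi}, and
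\[
L=\Delta+2n .
\]
Identify $\Sp^n$ with $\partial W$ by the Gauss map. Then $d\mu=\Phi\,dA$, the gradient along $\partial W$ is $\nabla^Wu=Q[\Phi]^{-1}\nabla u$, and the Dirichlet form of $-\Delta$ is
\begin{equation}\label{eq:dir}
E(u,v)=\int_{\partial W}\Phi^2\,\la\nabla^Wu,\nabla v\ra\,dA .
\end{equation}

Now let $\Phi$ be resonant, let $\eta$ be smooth, real and $G$-invariant, and put $e=1+t\eta$. The operator $B$ of the anisotropy $\Phi e$ is $u\mapsto B[e]^{-1}B[eu]$, and its form $M$ is $M(eu_0,\dots,eu_n)$. The eigenvalue $0$ of $L$ is simple in the class $\chi$. Hence, for small $t$, the operator $L$ of $\Phi e$ has exactly one eigenvalue $n-\kappa(t)$ near $0$. It is real and double, and it has an eigenfunction $Y_t/e$ of class $\chi$:
\begin{equation}\label{eq:eig}
\tr\big(B[e]^{-1}B[Y_t]\big)=-\kappa(t)\,\frac{Y_t}e,\qquad \int Y_t\bar Y\,d\mu=1 .
\end{equation}
Both $\kappa$ and $Y_t$ are smooth in $t$, and the same holds in families with several parameters. We write
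\[
\kappa(t)=n+\kappa_1t+\kappa_2t^2+\dots,\qquad Y_t=Y+tY_1+t^2Y_2+\dots .
\]
The anisotropy $\Phi e$ is resonant exactly when $\kappa(t)=n$. In that case its torque is a positive multiple of
\begin{equation}\label{eq:Tt}
T(t)=\im M\big(\bar Y_t^2/e,\,Y_t,\,Y_t,\,e,\dots,e\big).
\end{equation}

\begin{lemma}\label{lem:first}
We have $\kappa_1=\int\eta Z\,d\mu$.
\end{lemma}

\begin{proof}
The terms of order $t$ in \eqref{eq:eig} give
\begin{equation}\label{eq:Y1}
LY_1=\tr\big(B[\eta]B[Y]\big)+n\eta Y-\kappa_1Y .
\end{equation}
Multiply by $\bar Y$ and integrate. By \eqref{eq:sigma}, \eqref{eq:sym} and $\sigma_1(Y)=-nY$,
\[
\kappa_1=\int\eta\,\big(-n\,\sigma_1(|Y|^2)-2\sigma_2(Y,\bar Y)+n|Y|^2\big)\,d\mu .
\]
It remains to substitute $\sigma_1(|Y|^2)=2|dY|_g^2-3n|Y|^2$ and $2\sigma_2(Y,\bar Y)=n^2|Y|^2-\tr(B[Y]B[\bar Y])$.
\end{proof}

\section{The reduction to a planar equation}\label{sec:red}

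We use the equivariant centre manifold theorem in Hilbert spaces, with a parameter; see \cite{Mie} and \cite[Chapter~2]{HI}.

\begin{theorem}[Centre manifold theorem]\label{thm:cm}
Let $L$ be a self-adjoint operator with compact resolvent on a Hilbert space $\mathcal X$, with domain $\mathcal Z$, and let $\Pi$ be the projection onto $\ker L$. Let $\mathcal N:\mathcal Z\times\R\to\mathcal X$ be smooth near the origin, with $\mathcal N(0,p)=0$ and $D_u\mathcal N(0,0)=0$. Suppose that a compact group acts isometrically and commutes with $L$ and $\mathcal N$. Then, for each finite $k$, there is an equivariant $C^k$ map $\Theta$ from a neighbourhood of the origin in $\ker L\times\R$ to $\mathcal Z\cap(\ker L)^\perp$, with $\Theta(0,p)=0$ and $D_w\Theta(0,0)=0$, such that $u=w+\Theta(w,p)$ solves $\dot u=Lu+\mathcal N(u,p)$ whenever $w$ is a small solution of
\[
\dot w=\Pi\,\mathcal N\big(w+\Theta(w,p),p\big).
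\]
\end{theorem}

Let $\Phi$ be resonant with $Z\not\equiv0$. We apply the theorem, with $k=5$, to equation \eqref{eq:resc} for the anisotropies $\Phi(1+pZ)$. We take $\mathcal X=H^\ell(\Sp^n)$ and $\mathcal Z=H^{\ell+2}(\Sp^n)$, with $\ell$ large and with norms defined by powers of $1-\Delta$. The nonlinearity is smooth because $H^\ell$ is an algebra.

Write $w=zY+\bar z\bar Y$. The reduced vector field commutes with multiplication of $z$ by fifth roots of unity. So the only monomials of degree at most three in its Taylor expansion are $z$ and $z^2\bar z$. The tangent plane of the centre manifold at $0$ is invariant under the linearised equation. Hence the coefficient of $z$ is the real eigenvalue $\varepsilon=n-\kappa(p)$. By Lemma~\ref{lem:first}, $\kappa'(0)=\int Z^2d\mu>0$, so we may use $\varepsilon$ as the parameter. The reduced equation is
\begin{equation}\label{eq:ode}
\dot z=\varepsilon z+d\,z^2\bar z+O\big(|z|^4+|\varepsilon||z|^3\big),\qquad d\in\mathbb C .
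\end{equation}

To find the angular speed we test the equation against the infinitesimal rotation of $w$. When $n\ge4$, this is a constant multiple of the linear part of $\la XF,\nu\ra/\Phi$, the normal component of the Killing field.

\begin{lemma}[Flux identity]\label{lem:flux}
We have $\im d=-n\T$.
\end{lemma}

\begin{proof}
Let $p=0$. Equation \eqref{eq:resc} reads
\[
\partial_\tau u=Lu-\tr B[u]^2+\tr B[u]^3+O(\|u\|^4).
\]
Let $u_2$ be the quadratic part of $\Theta(w,0)$. Since $\dot w=O(|w|^3)$ and $\sigma_1(w)=-nw$, the quadratic terms give
\begin{equation}\label{eq:u2}
Lu_2=\tr B[w]^2=n^2w^2-2\sigma_2(w,w).
\end{equation}
The cubic part of the reduced field is $\Pi\mathcal N_3$, where $\mathcal N_3=-2\tr(B[w]B[u_2])+\tr B[w]^3$. We insert Newton's identity $\tr B^3=\sigma_1^3-3\sigma_1\sigma_2+3\sigma_3$, together with \eqref{eq:sigma} and $\sigma_1(u_2)=Lu_2-nu_2$. This gives
\[
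\mathcal N_3=n^3w^3+3\sigma_3(w,w,w)-2\big(n^2wu_2-2\sigma_2(w,u_2)\big)-n\,w\,\sigma_2(w,w).
\]

Take $z=e^{i\theta}$, and let a prime denote $\partial_\theta$. Since $\int Y^2d\mu=0$, we have $\int w'\mathcal N_3\,d\mu=2\im d$. By \eqref{eq:sym}, the first two terms of $\mathcal N_3$ contribute $\theta$-derivatives to this integral. So does the third, because \eqref{eq:sym} and \eqref{eq:u2} give
\[
\int w'\big(n^2wu_2-2\sigma_2(w,u_2)\big)\,d\mu=\frac12\int u_2\,Lu_2'\,d\mu=\frac14\Big(\int u_2\,Lu_2\,d\mu\Big)' .
\]
Only the last term survives averaging over $\theta$. Since $ww'=i(z^2Y^2-\bar z^2\bar Y^2)$, the average of $\int ww'\sigma_2(w,w)\,d\mu$ is $2\T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
By Lemma~\ref{lem:flux}, $\im d\ne0$. Put $z=\delta\rho e^{i\theta}$ and $\varepsilon=\delta^2(c-\re d)$, with $|c|\le c_0$. For $\frac12\le\rho\le2$ and small $\delta>0$, equation \eqref{eq:ode} gives
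\[
\dot\theta=\delta^2\big(\rho^2\im d+O(\delta)\big),\qquad
\frac{d(\rho^2)}{d\theta}=\frac{2\big(c+(\rho^2-1)\re d\big)}{\im d}+O(\delta).
\]
For $\delta=0$ the second equation is linear in $\rho^2-1$, and its solution with $\rho(0)=1$ has $\rho(2\pi)^2-1$ equal to a nonzero constant times $c$. Fix $c_0$ so small that this solution stays in $(\frac34,\frac32)$ on $[0,2\pi]$. For small $\delta>0$, the number $\rho(2\pi)-1$ is then continuous in $c$ and has opposite signs at $c=\pm c_0$. So it vanishes for some $c$, and \eqref{eq:ode} has a closed orbit around the origin.

This orbit gives a nonconstant periodic solution $u$ of \eqref{eq:resc}, of size $O(\delta)$ in $H^{\ell+2}$, with $p=O(\delta^2)$. It is smooth by parabolic regularity, and $\Id+B[u]>0$. Hence \eqref{eq:subst} defines a breather.

If $n\ge3$, then $-\Id\in G$ acts trivially on $\ker L$. Since $\Theta$ is equivariant, $u$ is even. If $n\ge4$, the reduced equation commutes with all rotations of $z$. Then $|z|$ is a periodic solution of a scalar autonomous equation, so it is constant, and $z=z_0e^{i\Omega\tau}$ with $\Omega\neq0$. By equivariance, $u(\tau)=u(0)\circ e^{\Omega\tau X/2}$. This is the form in Theorem~\ref{thm:rot}, with $\omega=\Omega/4n$.
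\end{proof}

\section{Anisotropies of rotational type}\label{sec:model}

For a resonant anisotropy and a real covector $\xi$, with $g$-dual vector $V$, we put
\begin{equation}\label{eq:S}
b(\xi)=g(B[Y]V,V),\qquad S(\xi)=\im\Big[b(\xi)^2\Big(3\bar Y\,\overline{b(\xi)}+d\bar Y(V)^2\Big)\Big].
\end{equation}
So $S$ is a real form of degree six on each cotangent space. It will govern the second variation of the torque. Below, $|\xi|$ is the $g$-norm. This section proves the following proposition.

\begin{proposition}\label{prop:base}
There are a resonant anisotropy with $Z\not\equiv0$, a point $\nu_0\in\Sp^n$ with trivial stabiliser in $G$, and a plane $\mathcal P\subset T^*_{\nu_0}\Sp^n$ annihilating the tangent space of the orbit $G\nu_0$, such that $S|_{\mathcal P}$ is not divisible by $|\xi|^2$.
\end{proposition}

\subsection{The planar factor}
Let $\lambda=n+\frac9{10}$ if $n\le3$, and $\lambda=4$ if $n\ge4$.

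\begin{lemma}\label{lem:planar}
There is a $G$-invariant anisotropy $\varphi$ on the $x$-plane whose operator $-\Delta_\varphi$ has the eigenvalue $\lambda$, with eigenspace spanned by the real and imaginary parts of a function $f$ of class $\chi$. Moreover $\im(\bar f\,df)$ vanishes nowhere.
\end{lemma}

\begin{proof}
With $v=\varphi f$, the eigenvalue equation is the periodic Sturm--Liouville problem
\begin{equation}\label{eq:SL}
-(v''+v)=(\lambda-1)\frac{\varphi''+\varphi}\varphi\,v .
\end{equation}
It has at most two independent solutions, and their Wronskian is a nonzero constant. So it suffices to find one eigenfunction of class $\chi$. If $n\ge4$, take $\varphi=1$ and $f=e^{2i\theta}$.

Let $k=5$ if $n=2$ and $k=10$ if $n=3$, and put $\delta=2\pi/k$. The lowest eigenvalue in the class $\chi$ is
\[
1+\min_v\frac{\int(|v'|^2-|v|^2)\,d\theta}{\int|v|^2\varphi^{-1}(\varphi''+\varphi)\,d\theta},
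\]
and it equals $4$ for $\varphi=1$. Let $v$ be continuous, with $v(j\delta)=e^{2ij\delta}$ for $j\in\mathbb Z$ and $v''+v=0$ between these points. The numerator is $2k(\cos\delta-\cos2\delta)/\sin\delta$. Let $\varphi$ tend, through smooth invariant anisotropies, to the support function of the regular $k$-gon with normal angles $j\delta$. Then the denominator tends to $2k(1-\cos\delta)/\sin\delta$. So the lowest eigenvalue is at most $2+2\cos\delta+o(1)$, which is less than $2.62$ for $k=5$ and less than $3.62$ for $k=10$. By continuity, the value $\lambda$ is attained on the segment from such a $\varphi$ to $1$.
\end{proof}

The functions $\cos\theta$ and $\sin\theta$ solve \eqref{eq:SL} with eigenvalue $1$ and have two zeros. Hence the spectrum of $-\Delta_\varphi$ begins with $0,1,1$, and all other eigenvalues exceed $1$.

\subsection{Separation of variables}
For $1<r<2$ put $a=r-1$ and
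\[
\Phi_r(x,y)=\big(\varphi(x)^r+|y|^r\big)^{1/r}.
\]
This function is $G$-invariant and $C^1$ on $\Sp^n$, and it is smooth on $\mathcal O=\{x\ne0,\ y\ne0\}$. Since $r<2$, the Hessian of $\Phi_r^r$ is bounded below by a positive constant on $\mathcal O\cap\Sp^n$. Hence $\Phi_r-c|\cdot|$ is convex for some $c>0$, locally uniformly in $r$. In particular, the Wulff shape $W_r$ has a $C^1$ boundary with Lipschitz Gauss map.

Parametrise $\{\Phi_r=1\}$ by $(s^{1/r}\hat x,(1-s)^{1/r}\hat y)$, where $\varphi(\hat x)=|\hat y|=1$. On this hypersurface $g$ is the restriction of $D^2(\Phi_r^r/r)$. The measure $\mu$ is a multiple of the cone measure of $W_r$, which is the $\ell^{r/a}$-sum of the Wulff shape of $\varphi$ and the unit ball. Therefore
\begin{align*}
g&=\frac a{r^2}\,\frac{ds^2}{s(1-s)}+s\,g_\varphi+(1-s)\,g_{\Sp^{m-1}},\\
d\mu&=C\,s^{2a/r-1}(1-s)^{ma/r-1}\,ds\,d\mu_\varphi\,d\hat y,\\
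\Delta&=\frac{r^2}a\,s(1-s)\,\partial_s^2+r\big(2-(n+1)s\big)\partial_s+\frac{\Delta_\varphi}s+\frac{\Delta_{\Sp^{m-1}}}{1-s}.
\end{align*}

Let $f_1$ be an eigenfunction of $-\Delta_\varphi$ with eigenvalue $\lambda'$, and let $f_2$ be a spherical harmonic of degree $l$ on $\Sp^{m-1}$. When $m=1$, only $l=0,1$ occur. Define $\alpha'$ and $\beta$ by
\begin{equation}\label{eq:ind}
\frac{\alpha'(\alpha'-1)}a+\alpha'=\lambda',\qquad \frac{\beta(\beta-1)}a+(m-1)\beta=l(l+m-2).
\end{equation}
We take the root $0$ if the corresponding eigenfunction is constant, and the root in $[1,\infty)$ otherwise. Consider the functions
\begin{equation}\label{eq:modes}
v=s^{\alpha'/r}(1-s)^{\beta/r}P(s)\,f_1(\hat x)f_2(\hat y),
\end{equation}
with $P$ a polynomial. By \eqref{eq:ind}, $-\Delta$ acts on $P$ without raising its degree, and it multiplies the leading coefficient in degree $j$ by
\[
\Lambda(\alpha'+\beta+jr),\qquad\text{where}\quad\Lambda(\gamma)=\frac{\gamma(\gamma-1)}a+n\gamma .
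\]
The function $\Lambda$ is strictly increasing on $\{0\}\cup[1,\infty)$. So there is one eigenfunction of each degree $j$. We call these the \emph{model eigenfunctions}. They are complete in $L^2(\mu)$, because $\mu$ is a product measure and polynomials are dense for every finite measure on $[0,1]$.

Each model eigenfunction is $C^1$ on $\Sp^n$. Indeed, each of $\varphi^{\alpha'}f_1$ and $|y|^\beta f_2$ is constant, linear, or homogeneous of degree greater than one. Hence, if $v$ has eigenvalue $\Lambda$, the vector field $\Phi_r^2\nabla v$ is continuous on $\partial W_r$. Its divergence is $-\Lambda\Phi_rv$ away from the submanifolds $\{x=0\}$ and $\{y=0\}$. These are removable for a continuous field, so
\begin{equation}\label{eq:weak}
E(u,v)=\Lambda\int uv\,d\mu\qquad\text{for all }u\in H^1(\partial W_r).
\end{equation}

We now choose the exponent. Put
\[
\alpha=\frac{2n-\lambda}{n-1},\qquad r_0=1+\frac{\alpha(\alpha-1)}{\lambda-\alpha}.
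\]
In every dimension $1<\alpha<2$ and $\lambda>2\alpha$. Hence $1<r_0<\alpha$.

\begin{lemma}\label{lem:kernel}
For $r=r_0$, the model eigenspace with eigenvalue $2n$ is spanned by the real and imaginary parts of $Y_*=s^{\alpha/r}f$. For $r$ near $r_0$, this double eigenvalue is strictly increasing in $r$.
\end{lemma}

\begin{proof}
For $\lambda'=\lambda$ and $l=j=0$, the eigenvalue is $\lambda+(n-1)\alpha'$. By \eqref{eq:ind}, $\alpha'$ increases strictly with $r$ and equals $\alpha$ at $r_0$, where the eigenvalue is $2n$.

Conversely, suppose that $r=r_0$ and $\alpha'+\beta+jr=\alpha$. Each nonzero summand is at least $1$, and $\alpha<2$, so exactly one summand is nonzero. It is not $jr$, because $r<\alpha<2r$. If $\beta=\alpha$, then $l\ge2$, and \eqref{eq:ind} gives
\[
2n-2=2m\le l(l+m-2)=\Lambda(\alpha)-2\alpha=2n-2\alpha,
\]
which is false. Hence $\alpha'=\alpha$ and $\lambda'=\lambda$, and Lemma~\ref{lem:planar} applies.
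\end{proof}

\subsection{Smoothing}
Let $\Phi_{r,t}$ be obtained from $\Phi_r$ by the heat semigroup of the round sphere at time $t>0$. This semigroup is an average of rotations and commutes with $O(n+1)$. Hence $\Phi_{r,t}$ is a $G$-invariant anisotropy with $Q[\Phi_{r,t}]\ge c$.

\begin{lemma}\label{lem:conv}
Let $r_j\to r\in(1,2)$ and $t_j\to0$. For each $i$, the $i$-th eigenvalue of the operator $-\Delta$ of $\Phi_{r_j,t_j}$ converges to the $i$-th model eigenvalue $\Lambda_i$ of $\Phi_r$. Along a subsequence, normalised eigenfunctions converge in $L^2$ and in $C^\infty_{\rm loc}(\mathcal O)$ to elements of the corresponding model eigenspace.
\end{lemma}

\begin{proof}
The anisotropies converge uniformly and in $C^\infty_{\rm loc}(\mathcal O)$. We identify the boundaries of their Wulff shapes with $\partial W_r$ by radial projection. As they are convex and $\partial W_r$ is $C^1$, their normals and area elements converge uniformly. Let $E_j$ and $Q_j$ be the corresponding forms \eqref{eq:dir} and matrices $Q$.

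For $v\in C^1(\Sp^n)$, the integrand of $E_j(v,v)$ is uniformly bounded, because $Q_j^{-1}\le1/c$. It converges almost everywhere, so $E_j(v,v)\to E(v,v)$. We use the first $i$ model eigenfunctions in the min-max principle. By \eqref{eq:weak}, the upper limit of the $i$-th eigenvalue is at most $\Lambda_i$.

On the other hand, $Q_j\ge c$ gives $E_j(u,u)\ge c'\int|\nabla^Wu|^2dA$. So, along a subsequence, the first $i$ orthonormal eigenfunctions converge weakly in $H^1$ and strongly in $L^2$ to orthonormal functions, and their eigenvalues converge. Let $u$ be one of the limits, with limiting eigenvalue $\lambda_\infty$. Passing to the limit in \eqref{eq:dir} gives
\[
E(u,v)=\lambda_\infty\int uv\,d\mu\qquad\text{for all }v\in C^1(\Sp^n).
\]
By \eqref{eq:weak}, $u$ is orthogonal to every model eigenfunction with eigenvalue different from $\lambda_\infty$. By completeness, it lies in the model eigenspace of $\lambda_\infty$. Since the $i$ limits are orthonormal, the largest limiting eigenvalue is at least $\Lambda_i$. Interior elliptic estimates give the convergence on $\mathcal O$.
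\end{proof}

\subsection{Proof of Proposition~\ref{prop:base}}

\emph{Step 1 (resonance).} By Lemma~\ref{lem:kernel}, there is $i$ with $\Lambda_{i-1}<\Lambda_i=\Lambda_{i+1}=2n<\Lambda_{i+2}$ at $r=r_0$, and $\Lambda_i-2n$ changes sign there. By Lemma~\ref{lem:conv} and the intermediate value theorem, there are $r_j\to r_0$ and $t_j\to0$ such that the $i$-th eigenvalue for $\Phi^j=\Phi_{r_j,t_j}$ is exactly $2n$.

The eigenfunctions with indices $i$ and $i+1$ span a $G$-invariant plane, which converges to the span of $\re Y_*$ and $\im Y_*$. Projecting onto the class $\chi$, we find in its complexification, for large $j$, an eigenfunction $Y^j$ of class $\chi$. Its real and imaginary parts span the plane. Hence $\Phi^j$ is resonant, and, after multiplication by constants, $Y^j\to Y_*$ in $C^\infty_{\rm loc}(\mathcal O)$.

Nonvanishing of $Z$ at a point is an open condition. So is nondivisibility of a binary form by a positive definite quadratic form. It is therefore enough to check the remaining assertions for $(\Phi_{r_0},Y_*)$ at points of $\mathcal O$. We write $r=r_0$ and $\Phi=\Phi_r$.

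\emph{Step 2 (the plane $\mathcal P$).} We work on $\{\Phi=1\}$, where $g=D^2\Phi$ and $g(B[u]V,V)=D^2(\Phi u)(V,V)$ for $u$ homogeneous of degree zero. Let $U(x)=\varphi(x)^\alpha f(x)$, so that $\Phi Y_*=\Phi^{1-\alpha}U$. For a tangent vector $V=(V_x,V_y)$,
\begin{equation}\label{eq:bmodel}
b=D^2U(V_x,V_x)+(1-\alpha)\,U\,g(V,V),\qquad dY_*(V)=DU\cdot V_x .
\end{equation}
Fix $\hat x$, a $g_\varphi$-unit vector $\hat v$ tangent to $\{\varphi=1\}$ at $\hat x$, and $\hat y$. If $n\le3$, put $\iota=0$. If $n\ge4$, put $\iota=1$, take $\hat v=X\hat x$, and choose $\hat y$ with $|X\hat y|^2=\frac12$. The points $(s^{1/r}\hat x,(1-s)^{1/r}\hat y)$, $0<s<1$, have trivial stabiliser. At such a point consider the tangent vectors
\[
V_x=s^{1/r}(V_1\hat x+V_2\hat v),\qquad V_y=-s(1-s)^{1/r-1}\big(V_1\hat y+2\iota V_2X\hat y\big),\qquad V_1,V_2\in\R .
\]
They are $g$-orthogonal to the orbit, and
\begin{equation}\label{eq:gV}
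g(V,V)=\frac s{1-s}\Big(aV_1^2+(1-s+2\iota s)V_2^2\Big).
\end{equation}
Let $\mathcal P$ be the plane of their dual covectors.

\emph{Step 3 (the function $Z$).} Taking $V_2=0$ in \eqref{eq:bmodel} and \eqref{eq:gV}, we get
\[
\frac b{g(V,V)}=\Big(\frac{\alpha(\alpha-1)(1-s)}{as}+1-\alpha\Big)Y_* .
\]
So $\tr(B[Y_*]B[\bar Y_*])\ge c\,s^{-2}|Y_*|^2$ for small $s$, whereas $|dY_*|_g^2\le Cs^{-1}|Y_*|^2$. Since $f(\hat x)\ne0$, we have $Z>0$ for small $s$.

\emph{Step 4 (the form $S$).} Let $q=df(\hat v)/f(\hat x)$, which is not real by Lemma~\ref{lem:planar}. By \eqref{eq:bmodel}, $S$ is congruent modulo $g(V,V)$ to $s^{4\alpha/r}S_0$, where
\[
S_0(V_1,V_2)=\im\big[b_0^2\,(3\bar f\,\bar b_0+\bar\ell_0^{\,2})\big]
\]
and $\ell_0$, $b_0$ are the first and second derivatives of $U$ at $\hat x$ in the direction $V_1\hat x+V_2\hat v$. The form $S_0$ does not depend on $s$. For $V_1=1$, homogeneity of $U$ gives
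\[
\ell_0=\alpha f\Big(1+\frac q\alpha V_2\Big),\qquad b_0=\alpha(\alpha-1)f\Big(1+\frac{2q}\alpha V_2\Big)+O(V_2^2).
\]
Therefore
\[
S_0(1,V_2)=2|f|^4\alpha^2(\alpha-1)^2(4\alpha-3)\,(\im q)\,V_2+O(V_2^2),
\]
and $S_0\ne0$. As $s$ varies, the irreducible real forms \eqref{eq:gV} are pairwise nonproportional, so at most three of them divide $S_0$. Any other value of $s$ gives the required point $\nu_0$.
\qed

\section{The torque}\label{sec:torque}

The anisotropy of Proposition~\ref{prop:base} may have a reflection symmetry that forces $\T=0$. We perturb it by a rapidly oscillating function. The second variation of the torque then contains nonlocal terms that we do not compute. As functions of the frequency $\xi$, they have at most the denominator $|\xi|^2$. One explicit local term has the denominator $|\xi|^4$, so they cannot cancel it.

\subsection{Proof of Theorem~\ref{thm:exist}}
Let $\Phi$, $\nu_0$ and $\mathcal P$ be as in Proposition~\ref{prop:base}. We claim that there are resonant anisotropies with nonzero torque arbitrarily close to $\Phi$ in $C^\infty$. Suppose that this is false.

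\emph{Step 1 (a Lagrange multiplier).} Let $\eta$ be $G$-invariant with $\int\eta Z\,d\mu=0$, so that $\kappa_1=0$. Let $T_2$ be the coefficient of $t^2$ in \eqref{eq:Tt}. By Lemma~\ref{lem:first}, the resonant members of the family $\Phi(1+t\eta+pZ)$ form a curve
\[
p=-\frac{\kappa_2\,t^2}{\int Z^2d\mu}+O(t^3).
\]
The torque vanishes along it. Hence
\begin{equation}\label{eq:lagr}
T_2=\vartheta\,\kappa_2,
\end{equation}
where $\vartheta$ is the first variation of $T$ in the direction $Z$, divided by $\int Z^2d\mu$. It does not depend on $\eta$.

\emph{Step 2 (oscillating perturbations).} Let $A$ and $\psi$ be smooth, real and $G$-invariant, with $\xi=d\psi\ne0$ on the support of $A$. We take
\[
\eta=\zeta_N-c_NZ,\qquad \zeta_N=N^{-1}A\cos(N\psi),\qquad N\to\infty,
\]
where $c_N=O(1/N)$ is chosen so that $\int\eta Z\,d\mu=0$. Put $\mathfrak b=b(\xi)/|\xi|^2$. By \eqref{eq:B}, both $\tr(B[\eta]B[Y])$ and $L(\mathfrak b\zeta_N)$ equal $-NA\,b(\xi)\cos(N\psi)$, up to bounded terms that tend weakly to zero in $L^2$. By \eqref{eq:Y1}, $L(Y_1-\mathfrak b\zeta_N)$ tends weakly to zero in $L^2$. The component of $Y_1-\mathfrak b\zeta_N$ in $\ker L$ also tends to zero. Elliptic estimates and Rellich's theorem give
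\begin{equation}\label{eq:corr}
Y_1=\mathfrak b\,\zeta_N+o(1),\qquad \eta=\zeta_N+o(1)\qquad\text{in }H^1 .
\end{equation}
In particular, $Y_1$ and $\eta$ tend to zero in $L^2$.

Let $v_0,\dots,v_n$ be fixed smooth functions, and let $u_i=v_i\zeta_N+o(1)$ in $H^1$ for $i=0,1$. Integrating by parts once and using that $\sin^2(N\psi)$ tends weakly to $\frac12$ on the support of $A$, we obtain
\begin{equation}\label{eq:lim}
M(u_0,u_1,v_2,\dots,v_n)\to-\frac12\int A^2v_0v_1\,\mathcal D\big(\xi^\sharp\otimes\xi,B[v_2],\dots,B[v_n]\big)\,d\mu .
\end{equation}
If $v_2=v$ and $v_3=\dots=v_n=1$, the mixed discriminant is
\begin{equation}\label{eq:disc}
\frac{|\xi|^2\sigma_1(v)-g(B[v]\xi^\sharp,\xi^\sharp)}{n(n-1)} .
\end{equation}

\emph{Step 3 (the nonlocal terms).} Call a quantity \emph{tame} if, as $N\to\infty$, it converges to
\[
\int A^2\,\frac{P(\xi)}{|\xi|^2}\,d\mu,
\]
where $P$ is a smooth field of quartic forms on $T^*\Sp^n$ that does not depend on $A$ or $\psi$.

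Consider a value of $M$ whose arguments contain fixed smooth functions and exactly two factors taken from $\eta,Y_1,\bar Y_1$. If both factors lie in the same argument, the term tends to zero, because their product tends to zero in $L^1$. If they lie in different arguments and one of them is $\eta$, the term is tame by \eqref{eq:corr} and \eqref{eq:lim}.

Multiply \eqref{eq:eig} by $v\det B[e]$, for a fixed smooth function $v$, and integrate:
\[
n\,M(v,Y_t,e,\dots,e)+\kappa(t)\,M(vY_t/e,e,\dots,e)=0 .
\]
This identity is linear in $Y_t$, and $\kappa_1=0$. So its terms of order $t^2$ show that
\[
\int Y_2\,Lv\,d\mu+\kappa_2\int vY\,d\mu\quad\text{is tame}.
\]
Taking $v=\bar Y$, we see that $\kappa_2$ is tame. Hence $\int Y_2\,Lv\,d\mu$ is tame for every $v$. Moreover, $Y_2$ is orthogonal to $\ker L$, by its normalisation and its class. It follows that $\int Y_2\,v\,d\mu$ is tame for every fixed smooth $v$.

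\emph{Step 4 (the local term).} We expand \eqref{eq:Tt} to second order. By the symmetry of $M$, each term containing $Y_2$ or $\bar Y_2$ is the integral of that function against a fixed smooth function. By Step~3, modulo tame quantities,
\[
T_2\equiv\im\Big[M(Y_1,Y_1,\bar Y^2,1,\dots,1)+4M(\bar Y\bar Y_1,Y_1,Y,1,\dots,1)\Big].
\]
We apply \eqref{eq:lim} and \eqref{eq:disc}. The terms with the factor $|\xi|^2\sigma_1$ are tame. By \eqref{eq:B},
\[
g\big(B[\bar Y^2]\xi^\sharp,\xi^\sharp\big)=2\bar Y\bar b+2\,d\bar Y(\xi^\sharp)^2-\bar Y^2|\xi|^2 .
\]
Therefore
\[
T_2\equiv\frac1{2n(n-1)}\int\frac{A^2}{|\xi|^4}\im\Big[b^2\big(2\bar Y\bar b+2\,d\bar Y(\xi^\sharp)^2\big)+4\bar Y\bar b\,b^2\Big]d\mu
=\frac1{n(n-1)}\int A^2\,\frac{S(\xi)}{|\xi|^4}\,d\mu .
\]

\emph{Step 5 (the contradiction).} Since $\kappa_2$ is tame, \eqref{eq:lagr} yields a field $P$ of real quartic forms such that
\[
\int A^2\,\frac{S(d\psi)-|d\psi|^2P(d\psi)}{|d\psi|^4}\,d\mu=0
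\]
for all $A$ and $\psi$ as in Step~2. After averaging, we may assume that $P$ is $G$-invariant, as $S$ is. The stabiliser of $\nu_0$ is trivial. So, by the slice theorem, every nonzero $\xi\in\mathcal P$ is the differential at $\nu_0$ of a $G$-invariant function $\psi$. Concentrating $A$ near the orbit of $\nu_0$, we get $S(\xi)=|\xi|^2P(\xi)$ on $\mathcal P$. This contradicts Proposition~\ref{prop:base} and proves the claim.

\emph{Step 6 (analyticity).} We now have a smooth resonant anisotropy $\Phi'$ with nonzero torque. Its function $Z'$ is not identically zero, by continuity. Approximate $\Phi'$ and $Z'$ in $C^\infty$ by $G$-invariant real analytic functions $\Phi''$ and $Z''$, for instance by the heat semigroup. By Lemma~\ref{lem:first}, $\kappa-n$ changes sign at $p=0$ along $\Phi'(1+pZ')$. Hence $\Phi''(1+pZ'')$ is resonant for some $p$, which tends to zero as the approximation improves. The conditions $\T\ne0$ and $Z\not\equiv0$ persist by continuity.
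\qed

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{thm:breather} and~\ref{thm:rot}]
Apply Theorem~\ref{thm:red} to the anisotropy of Theorem~\ref{thm:exist}. The eigenfunction $Y$ is real analytic by elliptic regularity, and so is $\Phi(1+pZ)$. This anisotropy is $G$-invariant. Hence it is even for $n\ge3$, and invariant under $e^{tX}$ for $n\ge4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The rescaled bodies form a periodic family of smooth, uniformly convex bodies, which gives the curvature bounds. Under \eqref{eq:subst}, the parabolic rescalings $\varrho^{-1}K_{\varrho^2t}$ correspond to the time translates of $u$. Since $u$ is periodic and nonconstant, their limits as $\varrho\to0$ are exactly these translates. They form a circle, and none is constant in time. This proves (i).

Every limit in (ii) is a dilate of some $K_{t_0}$. If $K_{t_0}$ shrank homothetically, then, by uniqueness for \eqref{eq:flow}, so would $K_t$ for $t\ge t_0$, necessarily towards the origin at time $0$. Then $u$ would be eventually constant, which is false. Finally, (iii) holds because a monotone periodic function is constant.
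\end{proof}

\end{document}
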